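\documentclass[a4paper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\def\bE{\mathbb E}\def\bR{\mathbb R}\def\bT{\mathbb T}\def\bZ{\mathbb Z}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cL{\mathcal L}
\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cY{\mathcal Y}
\def\sA{\mathsf A}\def\bst{\boldsymbol\tau}\def\one{\mathbf 1}
\newcommand{\ctr}[1]{{:}#1{:}}

\begin{document}

\title{Equilibrium fluctuation for an anharmonic chain\\ up to the optimal time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A chain of $N$ anharmonic oscillators, fixed at one end and under constant tension at the other, is perturbed by a noise conserving volume, momentum and energy. For nearly harmonic potentials, Olla and Xu proved that its equilibrium fluctuations obey the linearized Euler equations up to times $N^z$ with $z<6/5$. We show that for every non-quadratic potential whose second derivative lies between two positive constants, and for almost every temperature and tension, this holds if and only if $z<3/2$. At time $N^{3/2}$ the entropy field is still frozen, and each sound mode has acquired a random phase which is an explicit linear functional of that field. For the remaining parameters we obtain the range $z<4/3$.
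\end{abstract}

\section{Introduction}

In a chain of oscillators at equilibrium, the large-scale fluctuations of volume, momentum and energy split into two travelling sound modes and a heat mode at rest. This is the content of the linearized Euler equations. They arise when $N$ particles are observed for a time of order $N$. This article asks how long they remain valid.

We work with the model of Olla and Xu \cite{OX}. Neighbouring particles interact through a potential $V$, the first particle is tied to a wall, and a constant force $\tau$ acts on the last one. A noise on each bond preserves the three conserved quantities. The linearized Euler equations are derived for this model in \cite[Theorem 3.1]{OX}. In \cite[Theorem 3.3]{OX} they are extended to times $N^z$, $z<6/5$, provided that $\sup V''/\inf V''$ is close to one.

We know of no later improvement for a fixed anharmonic potential. Longer scales are understood for harmonic chains with noise \cite{JKO,KO}. Hayashi and Olla \cite{HO} derived stochastic Burgers equations for the sound modes when the anharmonicity vanishes with the scaling parameter. For a generic potential on the infinite line, nonlinear fluctuating hydrodynamics \cite{vB,Sp} predicts the dynamical exponents $3/2$ for sound and $5/3$ for heat.

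We remove the assumption of near harmonicity and, for generic parameters, find the exact range. Theorem \ref{thm:main} gives all $z<3/2$ when the isobar in the volume--energy plane has nonzero curvature at the equilibrium point. Theorem \ref{thm:crit} identifies the evolution at $z=3/2$. It shows that the linearized equations fail there if the sound speed varies with temperature. Both conditions hold for almost all parameters, for every non-quadratic $V$ in the class of \cite{OX}.

To leading order, the nonlinear part of a current is a sum of products of two modes. The noise relaxes modes of wave number $k$ at rate $k^2$. This alone gives $z<4/3$, the range obtained by block estimates for asymmetric exclusion in \cite{G}. We go further by using the Hamiltonian dynamics in two ways. First, under our boundary conditions the sound frequencies are odd multiples of the lowest one, so no three of them are resonant. Products of very long waves can therefore be removed by a normal form. Second, a heat mode can decay into two sound modes and, when the isobar is curved, a sound mode can decay into two heat modes. We prove, in a variational sense, that a relaxation rate $k^{2-\alpha}$ for sound implies the rate $k^{2-2\alpha/3}$ for heat, and that this implies the rate $k^{2-(1+2\alpha)/5}$ for sound. Iteration from $\alpha=0$ gives every $\alpha<1/3$. These rates are weaker than the predicted ones, but together with the normal form they suffice.

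The two decay channels are those of mode coupling theory \cite{vB,Sp}. Variational estimates on a hierarchy of polynomial degrees go back to the resolvent method of \cite{LQSY}, applied to chains in \cite{BG}. The removal of non-resonant quadratic terms is the classical normal form method, see \cite{Sh}. Our local replacement is a version of the Boltzmann--Gibbs principles of \cite{BR,GJ}. As in \cite{HO}, it needs no spectral gap on large boxes.

When the curvature vanishes, for instance for an even potential at zero tension, we only prove $z<4/3$. We do not treat periodic boundary conditions or a noise acting on the velocities alone.

\section{The microscopic model}

Let $V\in C^4(\bR)$ satisfy
\begin{equation}\label{eq:V}
0<\inf V''\le\sup V''<\infty .
\end{equation}
This is assumed throughout. Fix $\beta,\gamma>0$ and $\tau\in\bR$, and put $V_\tau(r)=V(r)-\tau r$ and $h=p^2/2+V_\tau(r)$. The state at site $x\in\{1,\dots,N\}$ is $\eta_x=(p_x,r_x)$. With the conventions $p_0=0$ and $V_\tau'(r_{N+1})=0$, let
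\begin{align*}
\cA&=\sum_{x=1}^N\Big[(p_x-p_{x-1})\partial_{r_x}+\big(V_\tau'(r_{x+1})-V_\tau'(r_x)\big)\partial_{p_x}\Big],\\
\cY_x&=(p_{x+1}-p_x)(\partial_{r_{x+1}}-\partial_{r_x})-\big(V'(r_{x+1})-V'(r_x)\big)(\partial_{p_{x+1}}-\partial_{p_x}).
\end{align*}
The generator is $\cL=\cA+\gamma\cS$, where $\cS=\frac12\sum_{x<N}\cY_x^2$. Let $\nu$ be the product measure with one-site density proportional to $e^{-\beta h}$. We write $E$ for its expectation and $\|\cdot\|$ for its $L^2$ norm. The operators $\cA$ and $\cY_x$ are antisymmetric under $\nu$. The process $\eta(t)$ is generated by $\cL$ and starts from $\nu$, and $\bE$ is its expectation. Time is not rescaled.

An orthonormal basis of the centered conserved quantities is
\[
\xi^p=\sqrt\beta\,p,\qquad \xi^0=\frac{h-Eh}{\sqrt{\Var h}},\qquad
\xi^\tau=c\sqrt\beta\,\big(r-Er-E[r\xi^0]\xi^0\big),
\]
where the speed of sound $c=c(\beta,\tau)>0$ is given by
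\begin{equation}\label{eq:c}
c^{-2}=\beta\big(\Var r-E[r\xi^0]^2\big).
\end{equation}
We mostly use the basis $\xi=(\xi^+,\xi^-,\xi^0)$ with $\xi^\pm=(\xi^\tau\mp\xi^p)/\sqrt2$, and set $c_\pm=\pm c$, $c_0=0$. The types $\pm$ are called \emph{sound} and the type $0$ is called \emph{heat}. One has $\cA\xi_x=J_{x-1}-J_x$ for $1\le x\le N$, where
\[
J^p_x=-\sqrt\beta\,V_\tau'(r_{x+1}),\qquad J^0_x=-\frac{p_xV_\tau'(r_{x+1})}{\sqrt{\Var h}},\qquad
J^\tau_x=-c\,\xi^p_x-c\sqrt\beta\,E[r\xi^0]J^0_x .
\]

Let $\Lambda(\vartheta)=\log Ee^{\vartheta\cdot\xi}$, and for small $\sigma\in\bR^3$ define $\vartheta(\sigma)$ by $\nabla\Lambda(\vartheta(\sigma))=\sigma$. For a profile $\sigma=(\sigma_x)$, the local Gibbs density is
\[
e_\sigma=\prod_x\exp\big\{\vartheta(\sigma_x)\cdot\xi_x-\Lambda(\vartheta(\sigma_x))\big\},\qquad E_\sigma X=E[e_\sigma X].
\]
For a constant profile put $\bst(\sigma)=E_\sigma V_\tau'(r)$. This function is even in $\sigma^p$. Integration by parts gives $E[V_\tau']=E[V_\tau'h]=0$ and $E[V_\tau'r]=1/\beta$, so that $\bst(\sigma)=c\sigma^\tau/\sqrt\beta+O(|\sigma|^2)$. For constant $\sigma$ and $1\le x<N$ it follows that
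\begin{equation}\label{eq:flux}
E_\sigma J^a_x=c_a\sigma^a+\tfrac12\sum_{b,d}G^a_{bd}\sigma^b\sigma^d+O(|\sigma|^3),\qquad a\in\{+,-,0\},
\end{equation}
with symmetric matrices $G^a$. The quadratic part of $E_\sigma J^0_x$ is a nonzero multiple of $\sigma^p\sigma^\tau$, and $\sigma^0$ enters at second order only through $J^p_x$. Hence
\begin{gather}
G^0_{++}=-G^0_{--}\ne0,\qquad G^0_{bd}=0\ \text{ otherwise},\label{eq:G0}\\
G^\pm_{00}=\pm\sqrt{\beta/2}\;\partial_{\sigma^0}^2\bst(0),\qquad G^\pm_{+0}=G^\pm_{-0}=\pm\varkappa\label{eq:Gs}
\end{gather}
for some $\varkappa\in\bR$. By first order perturbation, $\varkappa=G^+_{+0}$ is the derivative in $\sigma^0$ of the positive eigenvalue of the flux Jacobian. The $\sigma^0$ axis is tangent to the isobar, along which $d\sigma^0/d\beta=-\sqrt{\Var h}$. Thus $\varkappa=-\partial_\beta c/\sqrt{\Var h}$.

Our non-degeneracy condition is
\begin{equation}\label{eq:curv}
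\partial_{\sigma^0}^2\bst(0)\ne0 .
\end{equation}
It says that the isobar $\beta\mapsto(Er,Eh)$ has nonzero curvature at the given $\beta$.

\section{Euler system with boundary conditions}

For $H=(H_+,H_-,H_0)$ on $[0,1]$, define
\[
Y_N(t,H)=\frac1{\sqrt N}\sum_{x=1}^N H(x/N)\cdot\xi_x(t).
\]
Up to a constant change of basis and the unit of time, this is the fluctuation field of \cite{OX}. In our basis the backward Euler system is
\begin{equation}\label{eq:euler}
\partial_tH_a+c_a\partial_yH_a=0,\qquad H_+(t,0)=H_-(t,0),\qquad H_+(t,1)=-H_-(t,1).
\end{equation}
Its solutions are $H_0(t,y)=H_0(y)$ and $H_\pm(t,y)=\mathfrak h(\pm y-ct)$, where $\mathfrak h(y+2)=-\mathfrak h(y)$.

\begin{thm}\label{thm:main}
Let $H$ be a Lipschitz solution of \eqref{eq:euler}. Under \eqref{eq:curv}, for every $z<3/2$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\bE\Big[\sup_{0\le t\le N^z}\big|Y_N(t,H(t/N))-Y_N(0,H(0))\big|^2\Big]=0 .
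\end{equation}
Without \eqref{eq:curv}, the same holds for every $z<4/3$.
\end{thm}

To describe the critical scale, introduce the modes $U_j=\sum_{x=1}^N\sum_a u_j(x,a)\xi^a_x$, with wave numbers $k_j\in(-\pi,\pi]$ and frequencies $\omega_j$:
\begin{align*}
&\text{sound:}&&k_j\in\tfrac\pi N(\bZ+\tfrac12),&&u_j(x,\pm)=(2N)^{-1/2}e^{\pm ik_j(x-1/2)},&&\omega_j=ck_j;\\
&\text{heat:}&&k_j\in\tfrac{2\pi}N\bZ,&&u_j(x,0)=N^{-1/2}e^{ik_jx},&&\omega_j=0 .
\end{align*}
The components not listed are zero. The $3N$ vectors $u_j$ form an orthonormal basis. Put $\Theta_j=0$ for a heat mode. For a sound mode with $k_j=\theta/N$, put
\[
\Theta_j=\frac{2\varkappa\theta}{\sqrt N}\sum_{x=1}^N\cos^2(\theta x/N)\,\xi^0_x .
\]

\begin{thm}\label{thm:crit}
Assume \eqref{eq:curv}. Let $U_j$ be a sound or heat mode with $Nk_j=\theta$ fixed. For every $T>0$,
\[
\sup_{0\le t\le T}\Big|e^{-i\omega_jN^{3/2}t}U_j(N^{3/2}t)-e^{it\Theta_j(0)}U_j(0)\Big|\longrightarrow0\quad\text{in probability.}
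\]
\end{thm}

\begin{rem}\label{rem:sharp}
For a sound mode, $U_j(0)$ and $\Theta_j(0)$ converge to independent centered Gaussian variables with variances $1$ and $\frac32\varkappa^2\theta^2$. If $\varkappa\neq0$, then $(e^{i\Theta_j(0)}-1)U_j(0)$ does not tend to zero. Taking $\mathfrak h(y)=e^{i\theta y}$, we see that \eqref{eq:main} fails for every $z\ge3/2$, even in probability.
\end{rem}

\begin{prop}\label{prop:generic}
If $V_\tau$ is not symmetric about its minimum point, then \eqref{eq:curv} holds for all $\beta$ outside a discrete subset of $(0,\infty)$. If $V$ is not quadratic, then \eqref{eq:curv} and $\varkappa\ne0$ hold on an open set of $(\beta,\tau)$ of full Lebesgue measure.
\end{prop}

On this set, \eqref{eq:main} holds for all Lipschitz solutions if and only if $z<3/2$. Proposition \ref{prop:generic} is proved in Section \ref{sec:generic}.

\section{Equilibrium fluctuation}

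Let $\mu=N^{-3/2}$, unless another value in $[N^{-2},1]$ is specified. Define
\[
\cD(f)=\sum_{x<N}\|\cY_xf\|^2,\qquad\|f\|_1^2=\mu\|f\|^2+\cD(f),\qquad\|X\|_{-1}=\sup_f\frac{|E[fX]|}{\|f\|_1},
\]
where $f$ is bounded and smooth. A \emph{polynomial} means a polynomial in the $\xi^a_x$ whose degree is bounded independently of $N$.

Fix a mode $U_*$ with $|k_*|\le N^{-0.9}$, and write $\omega=\omega_*$. The sign $\lesssim$ hides a factor $C\{(1+N|k_*|)\log N\}^C$. The symbols $C$, $O(\cdot)$ and $\asymp$ involve only constants independent of $N$ and $k_*$.

\begin{prop}\label{prop:BG}
\textup{(a)} For any $\mu\in[N^{-2},1]$, $\|(\cA-i\omega)U_*\|_{-1}^2\lesssim N^{-2}\mu^{-1/2}$.

\textup{(b)} Under \eqref{eq:curv}, there are a polynomial $Z$ and a function $X$ such that
\[
N^{3/2}(\cA-i\omega)U_*=i\Theta_*U_*+(\cA-i\omega)Z+X,\qquad\|Z\|_1^2+\|X\|_{-1}^2\lesssim N^{1.4992}.
\]
\end{prop}

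This is proved in Section \ref{sec:BG}. All that matters about the last exponent is that it is below $3/2$. The following standard estimates convert it into a bound along trajectories.

\begin{lem}\label{lem:time}
Let $\mu\in[N^{-2},1]$ and $T,\epsilon>0$, and let $Z,Z_t$ be polynomials, with $Z_t$ Lipschitz in $t$. With suprema over $t\le T/\mu$,
\begin{gather}
\bE\sup|Z_t(\eta(t))|^2\le CN^\epsilon\sup\big(\|Z_t\|^2+\|\partial_tZ_t\|^2\big),\label{eq:t1}\\
\bE\sup\Big|\big[e^{-i\omega s}Z(\eta(s))\big]_0^t-\int_0^te^{-i\omega s}(\cA-i\omega)Z\,ds\Big|^2\le C\mu^{-1}\cD(Z),\label{eq:t2}\\
\bE\sup\Big|\int_0^te^{-i\omega s}\big\{(\cA-i\omega)Z+X\big\}ds\Big|^2\le CN^\epsilon\mu^{-1}\big(\|Z\|_1^2+\|X\|_{-1}^2\big).\label{eq:t3}
\end{gather}
\end{lem}

We first deduce the theorems. Put $W(t)=e^{-i\omega t}U_*(t)$ and note that $\cD(U_*)\le Ck_*^2$. Under \eqref{eq:curv}, Proposition \ref{prop:BG}(b), \eqref{eq:t2} and \eqref{eq:t3} give $\delta>0$ such that
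\begin{equation}\label{eq:W}
\bE\sup_{t\le TN^{3/2}}\Big|W(t)-W(0)-iN^{-3/2}\int_0^t\Theta_*(s)W(s)\,ds\Big|^2\lesssim N^{-\delta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $z\ge1$. Since $\|\Theta_*U_*\|\lesssim1$, \eqref{eq:W} gives
\[
\bE\sup_{t\le N^z}|W(t)-W(0)|^2\lesssim N^{-\delta}+N^{2z-3}.
\]
Without \eqref{eq:curv}, Proposition \ref{prop:BG}(a) and Lemma \ref{lem:time} with $\mu=N^{-z}$ give the bound $N^{3z/2-2}$ instead. In both cases we gain a power of $N$.

The Fourier coefficients of $\mathfrak h$ and $H_0$ at frequency $\theta$ are $O(1/(1+|\theta|))$. Keeping $|\theta|\le N^\epsilon$, we write $Y_N(t,H(t/N))$ as a combination of $O(N^\epsilon)$ terms $e^{-i\omega_jt}U_j(t)$ with bounded constant coefficients, plus a linear polynomial $Z_t$. Comparison of sums with integrals gives $\|Z_t\|+\|\partial_tZ_t\|\le CN^{-\epsilon/2}$. For small $\epsilon$ the bound above controls the first part. The second is controlled by \eqref{eq:t1}, used with exponent $\epsilon/2$.
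\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
For heat modes this is \eqref{eq:W}. For a sound mode, approximate $\cos^2(\theta y)$ in $L^2[0,1]$ by $1$-periodic trigonometric polynomials. The result for heat modes and stationarity give
\[
\sup_{s\le TN^{3/2}}\bE|\Theta_*(s)-\Theta_*(0)|^2\to0 .
\]
So $\Theta_*(s)$ can be replaced by $\Theta_*(0)$ in the integral equation \eqref{eq:W}, with an error whose supremum tends to zero in $L^1$. Since $\Theta_*(0)$ is tight, Gronwall's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:time}]
Iterating Burkholder's inequality over the independent sites gives $\|Z\|_{L^q}\le C_q\|Z\|$. Counting monomials gives $\|\cL Z\|_{L^q}+\|\cY_xZ\|_{L^q}\le C_qN^C\|Z\|$, with $C$ independent of $q$. Normalize the supremum on the right of \eqref{eq:t1} to be one. It\^o's formula for $|Z_t|^q$, $q$ even, and the inequalities of H\"older and Doob yield $\bE\sup|Z_t|^q\le C_qN^{C'}$, with $C'$ independent of $q$. Taking $q$ large proves \eqref{eq:t1}.

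We use the Kipnis--Varadhan inequality \cite[Section 2.5]{KLO}:
\[
\bE\sup_{t\le t_0}\Big|\int_0^tX_s(\eta(s))\,ds\Big|^2\le C\int_0^{t_0}\sup_f\frac{|E[fX_s]|^2}{\cD(f)}\,ds .
\]
Applied to $e^{-i\omega s}\cS Z$, and combined with Doob's inequality for the martingale in It\^o's formula, it gives \eqref{eq:t2}. By the Riesz theorem, $X=X'+X''$ with $\|X'\|^2\le\mu\|X\|_{-1}^2$ and $|E[fX'']|^2\le\|X\|_{-1}^2\cD(f)$. Apply the Cauchy--Schwarz inequality to $X'$ and the displayed inequality to $X''$. With \eqref{eq:t1} and \eqref{eq:t2}, this proves \eqref{eq:t3}.
\end{proof}

\section{Boltzmann--Gibbs principle}\label{sec:BG}

This section derives Proposition \ref{prop:BG} from three estimates on polynomials of the conserved quantities. Their proofs occupy Sections \ref{sec:diss} and \ref{sec:loc}.

\subsection{Kernels}

Let $\bT=\bZ/4N\bZ$. The formulas for the $u_j$ define functions on $\bT$. A \emph{kernel with $n\ge1$ legs} is a complex function $w$ on $(\bT\times\{+,-,0\})^n$. It represents the form
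\[
w(\sigma)=\sum w(x_1,a_1;\dots;x_n,a_n)\,\sigma^{a_1}_{x_1}\cdots\sigma^{a_n}_{x_n}.
\]
We allow sums over boundedly many $n$, and constants may depend on the number of legs. Identities between kernels are understood after symmetrization, which does not increase any norm below. With $\hat w$ the unitary Fourier transform and $k\in(-\pi,\pi]^n$, set
\[
\|w\|^2=\sum|\hat w|^2,\qquad\|w\|_{\pm1}^2=\sum(\mu+|k|^2)^{\pm1}|\hat w|^2 .
\]

Let $\nabla_i$ be the forward difference in leg $i$. The \emph{splitting} $B_i$ replaces leg $i$, at $(x,a)$, by two legs $(x,b),(x,d)$ with weight $\frac12G^a_{bd}$. The \emph{merging} $C_{ij}$ replaces legs $i,j$, at $(x,b),(x,d)$, by one leg $(x,a)$ with weight $G^a_{bd}$, and then takes the backward difference in $x$. Define
\[
\sA=i\Omega+\sum_iB_i\nabla_i+\sum_{i<j}C_{ij},
\]
where $\Omega$ is the Fourier multiplier $\sum_mc_{a_m}k_m-\omega$.

Summation over the free wave numbers gives, for $\mu\in[N^{-2},1]$,
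\begin{equation}\label{eq:B}
\|\nabla_iw\|_{-1}\le\|w\|,\qquad\|B_iw\|_{-1}^2\le C\sum\frac{|\hat w|^2}{(\mu+|k|^2)^{1/2}}\le C\|w\|\|w\|_{-1},
\end{equation}
and the trace inequalities
\begin{equation}\label{eq:trace}
\|w\|_{-1}^2\le C\|w\|^2\times\begin{cases}\mu^{-1/2}&\text{if one leg is at a fixed site},\\ \log N&\text{if $w$ has codimension two}.\end{cases}
\end{equation}
Codimension two means that two independent relations $x_i-x_j=\mathrm{const}$ hold on the support of $w$.

Fold $\bT$ onto $\{1,\dots,N\}$ by reflections. For each $x\in\bT^n$ choose $x^\sharp$ within bounded distance of the folded point, such that the $2n$ sites $x_i^\sharp,x_i^\sharp+1$ are distinct and lie in $\{1,\dots,N\}$. For symmetric $w$ put
\[
I(w)=\sum w(x_1,a_1;\dots;x_n,a_n)\,\xi^{a_1}_{x_1^\sharp}\cdots\xi^{a_n}_{x_n^\sharp}.
\]

Let $\cF$ be the space of centered one-site functions that are polynomial in $p$, with continuous coefficients of polynomial growth in $r$. An \emph{observable} is a linear combination of products $\psi_1(\eta_{x_1})\cdots\psi_m(\eta_{x_m})$ over distinct sites. Here $1\le m\le n$ with $n$ fixed, and the $\psi_i$ lie in a fixed finite-dimensional subspace of $\cF$. The \emph{symbol} $\tilde X$ of an observable $X$ is the Taylor polynomial of degree $n+1$ of $\sigma\mapsto E_\sigma X$, regarded as a kernel.

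\begin{prop}\label{prop:loc}
For any $\mu\in[N^{-2},1]$, $\|I(w)\|_{-1}\le C\|w\|_{-1}$, and every observable satisfies $\|X-I(\tilde X)\|_{-1}\lesssim\|X\|$.
\end{prop}

\begin{prop}\label{prop:transfer}
To each kernel $g$ with all legs in $\{3,\dots,N-2\}$ one can associate a polynomial $\cP(g)$ such that
\[
\|\cP(g)\|_1+\|(\cA-i\omega)\cP(g)-I(\sA g)\|_{-1}\lesssim\|g\|_1 .
\]
\end{prop}

We fix the scales
\[
K_0=N^{-0.76},\qquad K_s=N^{-0.7},\qquad K_h=N^{-0.64},\qquad\ell=N^{0.77}.
\]
A linear map on kernels is \emph{local} if it is a sum of at most $(\log N)^C$ compositions of boundedly many elementary maps. The elementary maps are splittings and mergings with arbitrary constant weights, and Fourier multipliers $m$ with $|\partial^\iota m|\le C_\iota N^CK_0^{-|\iota|}$ for all multi-indices $\iota$. We write $[w]\lesssim\lambda$ if there is a kernel $g$ with
\[
\|g\|_1^2+\|w-\sA g\|_{-1}^2\lesssim\lambda,
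\]
where $g$ is the image under a local map of the kernel from which $w$ was built (the kernel $v$ below).

\begin{prop}\label{prop:diss}
Assume \eqref{eq:curv}, and let $0\le\alpha<1/3$ and $P\ge K_0$. Suppose that on the support of $\hat v$ all wave numbers are $O(P)$ and $|k_1|\asymp P$.
\begin{enumerate}
\item[\textup{(i)}] If leg $1$ is sound, then $[v]\lesssim P^{\alpha-2}\|v\|^2$.
\item[\textup{(ii)}] If leg $1$ is heat, then $[v]\lesssim P^{2\alpha/3-2}\|v\|^2$.
\item[\textup{(iii)}] If legs $1,2$ are sound, $|k_2|\asymp P$ and $|\Omega|\le c|k_1|/2$, then $[B_1v]\lesssim P^{\alpha-1}\|v\|^2$.
\item[\textup{(iv)}] If leg $1$ is heat and $|\Omega|\le c|k_1|/2$, then $[B_1v]\lesssim P^{2(\alpha-1)/3}\|v\|^2$.
\end{enumerate}
\end{prop}

\subsection{Boundary layers}

Convolve the indicator of $[2\ell,N-2\ell]$ with a Schwartz kernel of mass one, scale $1/K_0$ and Fourier support in $[-K_0,K_0]$. Call the result $\chi$. It has bounded variation. Up to $O(N^{-\infty})$, it vanishes outside $[\ell,N-\ell]$ and equals one on $[3\ell,N-3\ell]$. For a kernel with two legs put $v^\circ=(\chi\otimes\chi)v$.

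Up to $O(N^{-\infty})$, a local map displaces legs by $o(\ell)$. A local image of $v^\circ$ can therefore be truncated to $\{3,\dots,N-2\}$, as long as $\|v\|\le N^C$. Write $X\equiv0$ if $X=(\cA-i\omega)Z+X'$ with a polynomial $Z$ and $\|Z\|_1^2+\|X'\|_{-1}^2\lesssim N^{1.4992}$. Propositions \ref{prop:loc} and \ref{prop:transfer} then give
\begin{equation}\label{eq:use}
I(w)\equiv0\quad\text{if }w\in\{v^\circ,B_1v^\circ\}\text{ and }[w]\lesssim N^{1.4992}.
\end{equation}

A pair of modes $(j,l)$ has \emph{class} $P\in\{\pi,\pi/2,\dots\}$ if $P/2<|k_j|\vee|k_l|\le P$. The pair with $k_j=k_l=0$ is put in the lowest class. Let $\one$ be the indicator that all legs lie in $\{1,\dots,N\}$, with $N$ replaced by $N-1$ for a leg that multiplies a current.

\begin{lem}\label{lem:layer}
Suppose that each component of $v$ is that of a sum $\sum m_{jl}u_j\otimes u_l$ over pairs of class $P$, where the rows and columns of $(|m_{jl}|)$ have sums at most $m$. Then $\|v\|^2\le CNPm^2$. If the pair with $k_j=k_l=0$ is absent, then
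\[
\|\one v-v^\circ\|_{-1}^2\le\frac{C\ell m^2}P,\quad\|B_1(\one v-v^\circ)\|_{-1}^2\le C\ell m^2,\quad\|B_1\one v\|_{-1}^2\le CNm^2 .
\]
\end{lem}

\begin{proof}
There are $O(NP)$ modes involved and $|u_j|\le N^{-1/2}$. By orthogonality, the sum of $|v|^2$ over one leg, with the other fixed, is at most $CPm^2$. This gives the first bound.

The function $\psi=\one-\chi\otimes\chi$ is negligible unless a leg lies within $3\ell$ of an end of the chain. So $\|\psi v\|^2\le C\ell Pm^2$. After separating two cases, we may assume that a given leg $i$ has wave number of modulus at least $P/2$. Then $v=\nabla_iv'$, where $v'$ has the same form with $Cm/P$ in place of $m$. Up to a shift, $\psi v=\nabla_i(\psi v')-v'\nabla_i\psi$. The supremum of $|\nabla_i\psi|$ over the other leg has bounded sum in $x_i$. By \eqref{eq:B} and \eqref{eq:trace},
\[
\|\psi v\|_{-1}^2\le C(\ell+\mu^{-1/2})m^2/P\le C\ell m^2/P .
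\]
The bound on $B_1\psi v$ follows from \eqref{eq:B}. For the last bound, repeat the argument with $\one,N$ in place of $\psi,\ell$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:BG}}

We call $\|\cdot\|_{-1}^2$ the \emph{cost} of a term, and write $\ctr X=X-EX$.

\smallskip\noindent\emph{Step 1: the quadratic current.}
For $1\le x<N$ put $\Phi^a_x=J^a_x-\frac12c_a(\xi^a_x+\xi^a_{x+1})$. Summation by parts gives
\begin{equation}\label{eq:R}
R_j:=(\cA-i\omega_j)U_j=\sum_{x<N}\nabla u_j(x)\cdot\Phi_x+R_j' .
\end{equation}
For a heat mode $R_j'=0$. For a sound mode, $R_j'$ is $ic(\sin k_j-k_j)U_j$ plus finitely many fixed functions in $\cF$ at the sites $1$ and $N$, with coefficients $O(|k_j|N^{-1/2})$. Indeed, $J_0$ has only a $p$ component and $J_N$ has only a $\tau$ component. The corresponding coefficients in $U_j$ are proportional to $\sin(k_j/2)$ and $\cos(k_j(N-\frac12))$.

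By \eqref{eq:flux}, $E_\sigma\Phi^a_x$ equals $\frac12\sum G^a_{bd}\sigma^b_x\sigma^d_x$, plus terms with a factor $\sigma_{x+1}-\sigma_x$, plus terms of degree at least three. Apply Proposition \ref{prop:loc} to $N^{3/2}R_*$. The last two kinds of terms have cost $\lesssim N$ by \eqref{eq:B} and \eqref{eq:trace}, and $N^{3/2}R_*'$ has cost $\lesssim\mu^{-1/2}\le N$. Thus
\begin{equation}\label{eq:w}
\|N^{3/2}R_*-I(w)\|_{-1}^2\lesssim N,\qquad w=N^{3/2}B_1(\one\nabla u_*).
\end{equation}
This holds for any $\mu\in[N^{-2},1]$. Since $\|w\|_{-1}^2\lesssim N\mu^{-1/2}$ by \eqref{eq:B}, part (a) follows.

From now on $\mu=N^{-3/2}$ and $\alpha=0.33$. On $\{1,\dots,N\}^2$, expand $w=\sum Q_{jl}u_j\otimes u_l$. The matrix $Q$ is symmetric, and summing geometric series gives
\begin{equation}\label{eq:Q}
|Q_{jl}|\lesssim\sum_\pm(1+N|k_j\pm k_l|)^{-1},
\end{equation}
with distances taken modulo $2\pi$. For two heat modes only the sign $+$ occurs. In particular the row sums of $(|Q_{jl}|)$ are $\lesssim1$.

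Call $(j,l)$ \emph{low} if $|k_j|\vee|k_l|\le K_s$, or if both are heat modes and $|k_j|\vee|k_l|\le K_h$. Split $w=\one w^{\rm lo}+\one w^{\rm hi}$ accordingly.

\smallskip\noindent\emph{Step 2: $I(\one w^{\rm hi})\equiv0$.}
Consider the part of class $P\ge K_s$. Its squared norm is $\lesssim NP$. By Lemma \ref{lem:layer}, replacing $\one$ by $\chi\otimes\chi$ costs $\lesssim\ell/K_s=N^{1.47}$. This cutoff shifts wave numbers by at most $K_0$. There are three cases.
\begin{itemize}
\item Pairs containing a sound mode with $|k|\ge P/4$. Proposition \ref{prop:diss}(i) gives the bound $NP^{\alpha-1}\le N^{1.469}$.
\item Pairs of heat modes. Here $P\ge K_h$, and Proposition \ref{prop:diss}(ii) gives $NP^{2\alpha/3-1}\le N^{1.4992}$.
\item The remaining pairs. They have $|Q_{jl}|\lesssim(NP)^{-1}$, so the squared norm is $\lesssim1$ and the cost is $\lesssim P^{-2}\le N^{1.4}$.
\end{itemize}
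Now apply \eqref{eq:use} and sum over the $O(\log N)$ classes.

\smallskip\noindent\emph{Step 3: the normal form.}
The observable $\sum_{\rm low}Q_{jl}\ctr{U_jU_l}$ has squared norm $\lesssim NK_h$. Its symbol is $\one w^{\rm lo}$ plus one-site terms with coefficients $O(|w^{\rm lo}(x,x)|)\lesssim K_h$. These cost $\lesssim NK_h^2/\mu=N^{1.22}$. Hence
\[
I(\one w^{\rm lo})\equiv\sum_{\rm low}Q_{jl}\ctr{U_jU_l}.
\]

The numbers $\Omega_{jl}=\omega_j+\omega_l-\omega$ are integer multiples of $c\pi/2N$. If $U_*$ is a heat mode, they vanish only for two heat modes, or for two sound modes with $k_j=-k_l$. In both cases $Q_{jl}=0$ by \eqref{eq:G0}.

If $U_*$ is a sound mode, then by parity $\Omega_{jl}=0$ only when one index is $*$ and the other is a heat mode. The sum of these terms is $U_*$ times the projection, onto the heat modes with $|k_l|\le K_s$, of
\[
N^{3/2}\sum_{x<N}\sum_{a,b=\pm}\nabla u_*(x,a)\,G^a_{b0}\,\overline{u_*(x,b)}\,\xi^0_x .
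\]
Use \eqref{eq:Gs} and $\nabla u_*(x,\pm)=\pm ik_*u_*(x,\pm)(1+O(k_*))$. To leading order, the coefficient of $\xi^0_x$ is
\[
i\varkappa N^{3/2}k_*|u_*(x,+)+u_*(x,-)|^2=2i\varkappa N^{1/2}k_*\cos^2(k_*(x-\tfrac12)).
\]
So the projection equals $i\Theta_*$ up to an error of squared norm $\lesssim(NK_s)^{-1}$. The resonant terms therefore sum to $i\Theta_*U_*$, up to a cost $\lesssim(NK_s\mu)^{-1}=N^{1.2}$.

Put $g_{jl}=Q_{jl}/(i\Omega_{jl})$ for the low pairs with $\Omega_{jl}\ne0$, and $g_{jl}=0$ otherwise. Let
\[
g=\sum g_{jl}u_j\otimes u_l,\qquad v=\nabla_1g,\qquad Z=\sum g_{jl}\ctr{U_jU_l}.
\]
In class $P$, Lemma \ref{lem:layer} applies to $g$ with $m\lesssim N$ and to $v$ with $m\lesssim NP$. Since $\cY_x(\xi_x+\xi_{x+1})=0$, we get $\|Z\|_1^2\le C\|g\|_1^2\lesssim N^3K_h^3=N^{1.08}$. By the Leibniz rule,
\[
(\cA-i\omega)Z=\sum i\Omega_{jl}g_{jl}\ctr{U_jU_l}+2\sum g_{jl}\ctr{R_jU_l}.
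\]
It remains to prove that the last sum is $\equiv0$.

\smallskip\noindent\emph{Step 4: $\sum g_{jl}\ctr{R_jU_l}\equiv I(B_1\one v)$.}
The terms $R_j'$ in \eqref{eq:R} occur only for pairs with $|k_j|,|k_l|\le K_s$. Their contribution has squared norm $\lesssim N^2K_s^3+N^3K_s^7$, and hence cost $\lesssim N^{1.4}$. The rest is the observable
\[
\sum\one v(x,a;y,b)\,\ctr{\Phi^a_x\xi^b_y},
\]
whose squared norm is at most $C\|v\|^2\lesssim N^{1.08}$. As in Step 1, its symbol is $B_1\one v$, plus terms of cost $\lesssim\|v\|^2$, plus the contact terms
\[
\sum_{s=0,1}\sum_{x<N}\sum_{a,b}v(x,a;x+s,b)\,(\Cov_\sigma-\Cov_0)(\Phi^a_x,\xi^b_{x+s}).
\]
The cost of these is at most a constant times that of the one-leg kernels $\one v(x,a;x+s,b)$.

Write $v(x,a;x+s,b)=\sum_\kappa v_\kappa e^{i\kappa x}$. We claim that $|v_\kappa|\lesssim K_h$. Let $q_j$ and $q_l$ be the wave numbers of $u_j(\cdot,a)$ and $u_l(\cdot,b)$. Then $\Omega_{jl}=c_aq_j+c_bq_l-\omega$ and
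\[
v_\kappa=\frac{\rm const}N\sum_{q_j+q_l=\kappa}g_{jl}\big(iq_j+O(K_h^2)\big).
\]
The sum has $O(NK_h)$ terms, so the remainder contributes $\lesssim NK_h^3\le K_h$. If $a\ne b$, the $\Omega_{jl}$ in the sum are distinct, so $\sum|g_{jl}|\lesssim N$ and the claim follows. If $a=b$, the symmetry of $g$ lets us replace $q_j$ by $\kappa/2$. Then $|\kappa g_{jl}|\lesssim1$: for sound because $|\kappa|\lesssim|\Omega_{jl}|$, and for heat by \eqref{eq:Q}. This proves the claim.

Multiplication by $\one$ increases the supremum of the Fourier coefficients by at most a factor $C\log N$. The contact terms therefore cost
\[
\lesssim NK_h^2\sum_\kappa(\mu+\kappa^2)^{-1}\le CN^2K_h^2\mu^{-1/2}=CN^{1.47}.
\]

\smallskip\noindent\emph{Step 5: $I(B_1\one v)\equiv0$.}
Consider the part of $v$ of class $P\le2K_h$. Its squared norm is $\lesssim N^3P^3$. If $P\le100K_0$, the last bound of Lemma \ref{lem:layer} gives the cost $\lesssim N^3K_0^2=N^{1.48}$. Otherwise replace $\one$ by $\chi\otimes\chi$, at cost $\lesssim\ell N^2K_h^2=N^{1.49}$.

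Take first the pairs of two sound modes, or of two heat modes, with $|k_j+k_l|\le P/10$. After the cutoff, both wave numbers have modulus at least $0.39P$, and $|\Omega|\le0.13cP$. Parts (iii) and (iv) of Proposition \ref{prop:diss} give, respectively,
\[
N^3K_s^{2+\alpha}\le N^{1.37},\qquad N^3K_h^{3+2(\alpha-1)/3}\le N^{1.37}.
\]

Every other pair satisfies $|\Omega_{jl}|\ge cP/20$ or $|Q_{jl}|\lesssim(NP)^{-1}$. For a mixed pair this follows by distinguishing whether the sound wave number has modulus above $P/4$. Over these pairs $\sum|g_{jl}|^2\lesssim N/P+N^2\lesssim N^2$. By \eqref{eq:B}, they cost $\lesssim N^2P\lesssim N^{1.36}$. Together with \eqref{eq:use}, this completes the proof.\qed

\section{Enhanced dissipation}\label{sec:diss}

This section proves Proposition \ref{prop:diss}, simultaneously for every number of legs and every choice of the implicit constants. We use that $[w]\lesssim\|w\|_{-1}^2$, that $[w]\lesssim\|g\|_1^2+[w-\sA g]$ for a local image $g$, and that bounds for $O(\log N)$ terms can be added. All cutoffs are smooth at scales at least of order $K_0$, so every map used below is local. A piece whose scale exceeds a small constant satisfies the required bound with $g=0$. We may therefore assume that all scales are small, and add wave numbers without reduction modulo $2\pi$.

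\begin{lem}\label{lem:crude}
Let $P,Q\ge K_0$.

\textup{(a)} If leg $i$ of $g$ has wave number $O(P)$, then $\|B_i\nabla_ig\|_{-1}^2+\|C_{ij}g\|_{-1}^2\le CP\|g\|^2$ for every $j\neq i$.

\textup{(b)} If all wave numbers of $w$ are $O(Q)$ and $|\Omega|\ge P/C$, then $[w]\lesssim QP^{-2}\|w\|^2$.
\end{lem}

\begin{proof}
The bound on the splitting follows from \eqref{eq:B}. For the merging, apply the Cauchy--Schwarz inequality to
\begin{equation}\label{eq:C}
|\widehat{C_{12}g}(k,\cdot)|\le C|k|N^{-1/2}\sum_q|\hat g(q,k-q,\cdot)|,
\end{equation}
where the sum has $O(NP)$ terms. For (b), take $g=w/(i\Omega)$, apply (a) to every leg, and note that $\mu+Q^2\le CQ$.
\end{proof}

Let $Q/P$ exceed a large constant. We call $g$ a \emph{$b$-pair at scales $(Q,P)$} if legs $1,2$ have type $b$, $|k_1|\asymp Q$, and $k_1+k_2$ and all other wave numbers are $O(P)$. Then $\Omega=O(P)$. Put
\[
\alpha_\pm=\alpha,\qquad\alpha_0=2\alpha/3,\qquad\Gamma_\pm(Q)=Q^{1+\alpha},\qquad\Gamma_0(Q)=Q^{(4+2\alpha)/3}.
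\]
Suppose that (iii) is known if $b=\pm$, and (iv) if $b=0$. This bound applies to the splitting of either leg of the pair. Lemma \ref{lem:crude}(a) applies to every term of $\sA g$ in which another leg is split or merged. Hence
\begin{equation}\label{eq:pair}
\|g\|_1^2+[\sA g-i\Omega g-C_{12}g]\lesssim\big(P+\Gamma_b(Q)\big)\|g\|^2 .
\end{equation}

\begin{lem}\label{lem:branch}
Let $v$ be as in Proposition \ref{prop:diss}, with leg $1$ of type $a$, and let $G^a_{bb}\ne0$. Assume \textup{(i)} and \textup{(iii)} if $b=\pm$, and \textup{(ii)} and \textup{(iv)} if $b=0$. Then
\[
[v]\lesssim\Big\{\frac1P+\frac{P^2Q^{\alpha_b-2}+P+\Gamma_b(Q)}{P^2Q}\Big\}\|v\|^2 .
\]
\end{lem}

\begin{proof}
Lemma \ref{lem:crude}(b) handles the region $|\Omega|\ge c|k_1|/4$, so we may assume $|\Omega|\le c|k_1|/2$. Fix a smooth nonzero $\zeta\ge0$ supported in $[1,2]$. Define a $b$-pair by
\[
\hat g(q,b;k-q,b;\cdot)=\frac{\sqrt{4N}\;\zeta(q/Q)}{G^a_{bb}\,(1-e^{-ik})\sum_{q'}\zeta(q'/Q)}\;\hat v(k,a;\cdot).
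\]
Then $\|g\|^2\le CP^{-2}Q^{-1}\|v\|^2$.

The kernel $C_{12}g$ equals $v$ plus constant multiples of the kernels obtained from $v$ by changing the type of leg $1$ to $a'\ne a$. This change shifts $\Omega$ by $(c_{a'}-c_a)k_1$. So these kernels have $|\Omega|\ge c|k_1|/2$, and they contribute $P^{-1}\|v\|^2$ by Lemma \ref{lem:crude}(b).

By (i) or (ii) at scale $Q$, $[\Omega g]\lesssim P^2Q^{\alpha_b-2}\|g\|^2$. The rest of $\sA g$ is bounded by \eqref{eq:pair}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:diss}]
Statement (i) is immediate for $\alpha=0$. Assume it for some $\alpha\in[0,1/3)$. We prove (iii), (ii) and (iv) for this $\alpha$, and then (i) with $(1+2\alpha)/5$ in place of $\alpha$. The iterates increase to $1/3$, and (i) for one exponent implies (i) for smaller ones. So this proves the proposition.

For (iii) and (iv), decompose $B_1v=\sum_Qw_Q$ according to the first new wave number, with $Q=2^mC_0P$, $m\ge0$, and $C_0$ large. For $m=0$ all wave numbers are $O(P)$. For $m\ge1$ both new ones are $\asymp Q$. In each case $\|w_Q\|^2\le CQ\|v\|^2$. We normalize $\|v\|=1$.

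\smallskip\noindent\emph{Proof of} (iii). For $m=0$, apply (i) to the old leg $2$. For $m\ge1$, apply (i) to the components with a new sound leg. Both give $Q^{\alpha-1}\le P^{\alpha-1}$. The component with two new heat legs has $|\Omega|\asymp P$, because the splitting shifts $\Omega$ by $\mp ck_1$. By the trivial bound and Lemma \ref{lem:crude}(b), it contributes
\[
\min(Q^{-1},Q^2P^{-2})\le P^{-2/3}\le P^{\alpha-1}.
\]

\smallskip\noindent\emph{Proof of} (ii). By \eqref{eq:G0}, Lemma \ref{lem:branch} applies with $a=0$, $b=+$ and $Q=P^{2/3}$. Here $P^2Q^{\alpha-2}=\Gamma_+(Q)\ge P$. The resulting bound is $P^{-2}Q^\alpha=P^{2\alpha/3-2}$.

\smallskip\noindent\emph{Proof of} (iv). By \eqref{eq:G0}, the two new legs have the same sound type, so $|\Omega|\asymp P$ on $w_Q$. For $m=0$, Lemma \ref{lem:crude}(b) gives $[w_Q]\lesssim1$. For $Q\ge P^{2/3}$, (i) gives $[w_Q]\lesssim Q^{\alpha-1}\le P^{2(\alpha-1)/3}$.

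In the remaining range take $g=w_Q/(i\Omega)$. This is a sum of two sound pairs, and $\|g\|^2\le CQP^{-2}$. Since $Q\le P^{2/3}$, the right side of \eqref{eq:pair} is at most
\[
C(P+Q^{1+\alpha})QP^{-2}\le CP^{2(\alpha-1)/3}.
\]
By \eqref{eq:C}, $\|C_{12}g\|^2\le CP^2Q\|g\|^2\le CQ^2$. The merged leg has wave number $\asymp P$, so (i) and (ii) give
\[
[C_{12}g]\lesssim Q^2P^{2\alpha/3-2}\le P^{2(\alpha-1)/3}.
\]

\smallskip\noindent\emph{Improvement of} (i). By \eqref{eq:Gs} and \eqref{eq:curv}, Lemma \ref{lem:branch} applies with $a=\pm$, $b=0$ and $Q=P^{3/5}$. Here $P^2Q^{2\alpha/3-2}=\Gamma_0(Q)\ge P$. The resulting bound is $P^{-2}Q^{(1+2\alpha)/3}=P^{(1+2\alpha)/5-2}$.
\end{proof}

\section{Local equilibrium}\label{sec:loc}

This section proves Propositions \ref{prop:loc} and \ref{prop:transfer}. Let $\Pi_x$ be the conditional expectation given $\xi_x+\xi_{x+1}$ and all sites other than $x,x+1$. The only coercivity we need is \cite[Lemma 6.2]{OX}:
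\begin{equation}\label{eq:two}
\|f-\Pi_xf\|\le C\|\cY_xf\| .
\end{equation}
To see it directly, note that along the flow of $\cY_x$ the difference $u=r_{x+1}-r_x$ solves $\ddot u=-4\{V'(r+u/2)-V'(r-u/2)\}$ with $r$ constant. By \eqref{eq:V} the orbits are closed and have bounded period. The flow is Hamiltonian, so $\Pi_x$ is the time average over an orbit, and Wirtinger's inequality gives \eqref{eq:two}.

The conditional law is invariant under the exchange of $p_x,p_{x+1}$ and under the exchange of $\eta_x,\eta_{x+1}$. In particular, the latter changes $f$ by at most $C\|\cY_xf\|$ in $L^2$. Call a function $\Psi(\eta_1,\eta_2)$ \emph{exact} if $\Pi_1\Psi=0$. Derivatives along $\cY_1$ are exact, and so are differences under either exchange.

\begin{lem}\label{lem:reduce}
If $\psi\in\cF$ is orthogonal to the conserved quantities, there are finitely many $\psi_m',\psi_m''\in\cF$ such that $\psi(\eta_1)-\sum_m\psi_m'(\eta_1)\psi_m''(\eta_2)$ is exact.
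\end{lem}

The proof of this lemma is given at the end of the section.

\begin{proof}[Proof of Proposition \ref{prop:loc}]
Let $\|f\|_1\le1$. For fixed $\psi_1,\dots,\psi_m\in\cF$ define
\[
F_{\psi_1,\dots,\psi_m}(x)=E\Big[f\prod_i\psi_i(\eta_{x_i^\sharp})\Big],\qquad x\in\bT^m .
\]
Products over different sets of sites are orthogonal, so $\|F\|\le C\|f\|$ by Bessel's inequality.

Replace each $x^\sharp$ by any tuple of distinct sites within bounded distance of it. This takes boundedly many exchanges of neighbouring sites, each involving one of the points. We move each exchange onto $f$ and apply Bessel's inequality for each bond. By \eqref{eq:two}, $F$ changes by $O(1)$ in $\ell^2$. In particular $\|\nabla_iF\|\le C$, so $\|F\|_1\le C$. Taking conserved $\psi_i$ proves the first assertion.

For the second, expand $X$ using an orthonormal family consisting of the $\xi^a$ and of functions orthogonal to them. It suffices to treat
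\[
X=\sum_xw(x)\prod_i\psi_i(\eta_{x_i})
\]
with an error $\lesssim\|w\|$. By the above, $E[fX]=\sum_xw(x)F_{\psi_1,\dots,\psi_m}(x)+O(\|w\|)$. If all $\psi_i$ are conserved, we are done.

Otherwise, say that $\psi_1$ is orthogonal to the conserved quantities. Against an exact function on the bond $(y,y+1)$, we may replace $f$ by $f-\Pi_yf$. So Lemma \ref{lem:reduce}, \eqref{eq:two} and Bessel's inequality give
\[
F_{\psi_1,\psi_2,\dots}(x_1,x_2,\dots)=\sum_{m'}F_{\psi_{m'}',\psi_{m'}'',\psi_2,\dots}(x_1,x_1,x_2,\dots)+O(1)\quad\text{in }\ell^2 .
\]
Exact functions have mean zero under every homogeneous Gibbs measure. Hence $E_\sigma\psi_1=\sum E_\sigma\psi_{m'}'\,E_\sigma\psi_{m'}''$, and the same replacement in the symbol is an identity.

Decompose the new factors into conserved and orthogonal parts. A term in which all factors are conserved gives $I$ of its symbol, up to $O(\|w\|)$. In any other term, make one more replacement. The resulting term involves $F$ on a set of codimension two, so it is $\lesssim\|w\|$ by \eqref{eq:trace}. Every kernel in its symbol also has codimension two, and is bounded in the same way.
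\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
Define
\[
\cP(g)=g(\partial_\rho)\,e_\rho\big|_{\rho=0}.
\]
With $\nabla\vartheta_x=\vartheta(\rho_{x+1})-\vartheta(\rho_x)$ and $\rho$ supported away from the ends,
\[
\cY_xe_\rho=-e_\rho\,\nabla\vartheta_x\cdot\cY_x\xi_x,\qquad\cA e_\rho=e_\rho\sum_x\nabla\vartheta_x\cdot(J_x-E_\rho J_x).
\]
The centering in the second formula is allowed because $E[\cA e_\rho]=0$.

Each term of the power series $\nabla\vartheta_x$ can be written with a factor $\nabla\rho_x$. Therefore $\cA\cP(g)$ is a sum of terms of the following kind: a first difference of $g$, times a centered function on a bond, times centered functions at other distinct sites. Each product over a given set of sites receives boundedly many contributions. By orthogonality, $\|\cA\cP(g)\|\le C\|\nabla g\|$. In the same way $\cD(\cP(g))\le C\|\nabla g\|^2$ and $\|\cP(g)\|\le C\|g\|$.

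Since $|\omega|\le\mu^{1/2}$, the observable $X=(\cA-i\omega)\cP(g)$ satisfies $\|X\|\le C\|g\|_1$. By Proposition \ref{prop:loc}, it remains to show that $\|\tilde X-\sA g\|_{-1}\lesssim\|g\|_1$.

As $g$ vanishes near the ends, we may compute $\tilde X$ for the periodic chain on $\bT$. It is obtained by applying $g(\partial_\rho)$ at $\rho=0$ to
\begin{equation}\label{eq:gen}
E[e_\sigma(\cA-i\omega)e_\rho]=\exp\Big\{\sum_x\sigma_x\cdot\rho_x+\sum_x\lambda(\sigma_x,\rho_x)\Big\}\big(\mathfrak b(\sigma,\rho)-i\omega\big).
\end{equation}
Here
\[
\lambda(\sigma,\rho)=\Lambda(\vartheta(\sigma)+\vartheta(\rho))-\Lambda(\vartheta(\sigma))-\Lambda(\vartheta(\rho))-\sigma\cdot\rho
\]
contains only monomials of degree at least two in each variable, because $\nabla\Lambda(\vartheta(\rho))=\rho$. Also
\[
\mathfrak b(\sigma,\rho)=\sum_x\nabla\vartheta_x\cdot(E'J_x-E_\rho J_x),
\]
where $E'$ refers to the density proportional to $e_\sigma e_\rho$. Each homogeneous component of $\mathfrak b$ is a sum of local monomials containing both $\sigma$ and a factor $\nabla\rho_x$. Antisymmetry of $\cA$ gives $\mathfrak b(\sigma,\rho)=-\mathfrak b(\rho,\sigma)$. So each component can also be written with the gradient on $\sigma$.

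Expand \eqref{eq:gen}, leaving $\exp\sum\sigma_x\cdot\rho_x$ as it is, and call each factor coming from $\lambda$ or $\mathfrak b$ a vertex. Pair the resulting kernel with a test kernel $\varphi$. A vertex of degree $m\ge1$ in $\rho$ and $m'\ge1$ in $\sigma$ places $m$ legs of $g$ and $m'$ legs of $\varphi$ at the same or adjacent sites. All other legs are matched one to one. Let $d$ be the sum of $m+m'-2$ over the vertices.

Decompose $g$ and $\varphi$ into dyadic pieces, on which $(\mu+|k|^2)^{1/2}$ is of order $K$ and $K'$ respectively. By the Cauchy--Schwarz inequality in Fourier variables, identifying two legs of $g$ multiplies its norm by at most $CK^{1/2}$, and likewise for $\varphi$. Put the gradient on the piece of smaller scale, and recall that $|\omega|\le C(K\wedge K')$. The pairing of two pieces is then at most
\[
C(K\wedge K')(K\vee K')^{d/2}\|g\|\|\varphi\| .
\]
For $d\ge2$ this is at most $C\|g\|_1\|\varphi\|_1$, so these terms are acceptable errors. They include every term containing $\lambda$. Terms with a gradient on both $\sigma$ and $\rho$ are acceptable as well.

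What remains is $-i\omega$ and the components of $\mathfrak b$ of total degree two and three. The part of $\mathfrak b$ linear in $\rho$ is $\sum_x\nabla\rho_x\cdot E_\sigma J_x$. By \eqref{eq:flux} and antisymmetry, these components are, up to acceptable errors,
\[
\sum_{x,a}c_a\sigma^a_x\nabla\rho^a_x+\frac12\sum_{x,a,b,b'}G^a_{bb'}\big(\sigma^b_x\sigma^{b'}_x\nabla\rho^a_x-\rho^b_x\rho^{b'}_x\nabla\sigma^a_x\big).
\]
They act on $g$ as $\sum_ic_{a_i}\nabla_i+\sum_iB_i\nabla_i+\sum_{i<j}C_{ij}$. Finally $e^{ik}-1=ik+O(k^2)$, and a multiplier of size $O(|k|^2)$ is acceptable.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:reduce}]
Let $\cR$ be the subspace of those $\psi\in\cF$ for which the conclusion holds. Suppose that $\Psi$ is exact and is a finite sum of products of functions from $\cF+\bR$ at sites $1$ and $2$. Then the sum of its two one-site projections lies in $\cR$, because $\psi(\eta_1)-\psi(\eta_2)$ is always exact.

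Let $\phi(p),\zeta(r)\in\cF$. The choice $\Psi=\zeta(r_1)(\phi(p_1)-\phi(p_2))$ shows that $\phi\zeta\in\cR$. Such products are orthogonal to the conserved quantities. It therefore remains to treat $\psi=A(p)+B(r)$, where $A,B$ are centered and
\[
E[Ap]=E[Br]=E[(A+B)h]=0 .
\]

For any centered $A,B\in\cF$ with $E[Ap]=E[Br]=0$, solve
\[
A=p\phi-\beta^{-1}\phi',\qquad B=V_\tau'\zeta-\beta^{-1}\zeta' .
\]
Here $\phi$ is a polynomial and $\zeta(r)=\beta e^{\beta V_\tau(r)}\int_r^\infty Be^{-\beta V_\tau}$. By \eqref{eq:V} and $EB=0$, both $\zeta$ and $\zeta'$ have polynomial growth. Integration by parts gives
\[
E\phi=E\zeta=0,\qquad E\phi'=\beta^2E[Ah],\qquad E\zeta'=\beta^2E[Bh].
\]
Take $\Psi=\cY_1[(\phi(p_2)-\phi(p_1))(\zeta(r_2)-\zeta(r_1))]$. Each of its one-site projections is
\[
(p\phi+E[p\phi])(\zeta'+E\zeta')-(V_\tau'\zeta+E[V_\tau'\zeta])(\phi'+E\phi').
\]
Modulo the products already treated, this equals $2E[\zeta']A-2E[\phi']B$. Thus
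\[
E[Bh]A-E[Ah]B\in\cR .
\]
Since $p^2$ and $V$ are not affine, there are admissible $A_0,B_0$ with $E[A_0h]=E[B_0h]=1$. Then $A-E[Ah]B_0$, $B-E[Bh]A_0$ and $A_0-B_0$ lie in $\cR$. If $E[(A+B)h]=0$, so does $A+B$.
\end{proof}

\section{Generic parameters}\label{sec:generic}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
Fix $\tau$, and let $r_\tau$ minimize $V_\tau$. The functions $\bar r=Er$ and $\bar h=Eh$ are analytic in $\beta$, and $\partial_\beta\bar h<0$. Condition \eqref{eq:curv} fails exactly where $\partial_\beta(\partial_\beta\bar r/\partial_\beta\bar h)=0$. If these zeros accumulate in $(0,\infty)$, then $\bar r=a+b\bar h$ for all $\beta$, with constants $a,b$.

We have $\bar h\ge(2\beta)^{-1}+\min V_\tau$. The identity $E[(r-r_\tau)V_\tau']=1/\beta$ and \eqref{eq:V} give $\bar r-r_\tau=O(\beta^{-1/2})$. Letting $\beta\to0$ shows that $b=0$. Hence, for all $\beta>0$,
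\[
0=\int(r-a)e^{-\beta V_\tau(r)}dr=\beta\int e^{-\beta u}\Big(\int_{\{V_\tau\le u\}}(r-a)\,dr\Big)du .
\]
By uniqueness of the Laplace transform, every sublevel interval of $V_\tau$ is centered at $a$. So $V_\tau$ is symmetric about $a=r_\tau$, which proves the first assertion.

Suppose now that $V$ is not quadratic. If $V_\tau$ is symmetric about $r_\tau$, so is $V''$. The centers of symmetry of a continuous non-constant function form a discrete set, since two centers at distance $d$ give a period $2d$. Thus \eqref{eq:curv} holds for almost every $(\beta,\tau)$.

The function $c$ is analytic, so it remains to show that $\partial_\beta c$ is not identically zero. The variable $y=\sqrt\beta(r-r_\tau)$ has density proportional to $e^{-\Upsilon}$, where
\[
\Upsilon(y)=\beta\big\{V_\tau(r_\tau+y/\sqrt\beta)-V_\tau(r_\tau)\big\}\asymp y^2
\]
uniformly in $\beta,\tau$. Formula \eqref{eq:c} becomes
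\[
c^{-2}=\Var y-\frac{\Cov(y,\Upsilon)^2}{\frac12+\Var\Upsilon}.
\]
As $\beta\to\infty$, $\Upsilon(y)\to V''(r_\tau)y^2/2$, and so $c^2\to V''(r_\tau)$. As $\beta\to0$, the functions $\Upsilon$ for two fixed tensions differ by $O(\sqrt\beta|y|)$, so the two values of $c^{-2}$ differ by $o(1)$. If $c$ were independent of $\beta$, then $V''(r_\tau)$ would be independent of $\tau$, and $V$ would be quadratic. Both conditions are open, and the proof is complete.
\end{proof}

\end{document}
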